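\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\DM}{{DM}}
\newcommand{\EM}{{EM}}
\newcommand{\HZ}{{H\Z}}
\newcommand{\Sm}{{\mathbf{Sm}}}
\newcommand{\eff}{{\mathrm{eff}}}
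\newcommand{\fr}{{\mathrm{fr}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\mot}{{\mathrm{mot}}}
\newcommand{\Nis}{{\mathrm{Nis}}}
\newcommand{\id}{{\mathrm{id}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\colim}{\varinjlim}

\begin{document}

\title{Slices and transfers over a base scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any quasi-compact quasi-separated scheme, the positive slices of an $S^1$-spectrum are effective motives in exactly one way, and that the slices in the range $[n,2n)$ jointly carry framed transfers. Over a large class of noetherian schemes, these motives are complexes of sheaves with transfers in the sense of Voevodsky. No prime is inverted.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The slice tower of Voevodsky \cite{VOpen} filters a motivic spectrum according to how often it is a suspension with respect to $T=\A^1/(\A^1\setminus0)\simeq\P^1$. For a $T$-spectrum over a perfect field, the layers are modules over motivic cohomology \cite{VZero,LevineHC,Pelaez}. An $S^1$-spectrum $E$ has a slice tower as well,
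\[
\ldots\to f_{n+1}E\to f_nE\to\ldots\to f_0E=E,
\]
with layers $s_nE$, but $E$ comes with no transfers. Levine showed that $s_0E$ need not acquire any, and that the higher slices do so up to a filtration.

\begin{IntroThm}[Levine \cite{LevineST}]\label{thm:Levine}
Let $E$ be an $S^1$-spectrum over a field of characteristic zero, and let $n\ge1$. Then $s_nE$ has a natural tower whose layers are Eilenberg--MacLane spectra of effective motives.
\end{IntroThm}

This suggests three questions.
\begin{enumerate}
\item Over which base schemes is $s_nE$ itself a motive?
\item How many consecutive slices can be given transfers at once?
\item When are the transfers on $s_nE$ given by Voevodsky's finite correspondences?
\end{enumerate}

To make sense of (1) we need effective motives over an arbitrary scheme $S$. Let $\SH^\fr_{S^1}(S)$ be the category of $S^1$-spectra with framed transfers \cite{EHKSY}. The constant sheaf $\Z$, with transfers given by degrees, is a commutative algebra in it, and we write $\DM^\eff_\fr(S)$ for its category of modules. By Hoyois \cite{Hoyois}, inverting $T$ in $\DM^\eff_\fr(S)$ gives the modules over Spitzweck's motivic cohomology spectrum $\HZ$. Let
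\[
\EM:\DM^\eff_\fr(S)\to\SH_{S^1}(S)
\]
be the forgetful functor. Our main result is that the base plays no role.

\begin{IntroThm}\label{thm:Main}
Let $S$ be a quasi-compact quasi-separated scheme and let $n\ge1$. Then $\EM$ commutes with the slice towers, and restricts to an equivalence from the category of $n$-slices in $\DM^\eff_\fr(S)$ to the category of $n$-slices in $\SH_{S^1}(S)$. In particular, for every $E\in\SH_{S^1}(S)$ there is a motive $M_n(E)$, natural in $E$, with
\[
s_nE\simeq\EM(M_n(E)),
\]
and the space of such motivic structures on $s_nE$ is contractible.
\end{IntroThm}

The proof is in section~\ref{sec:Slices}. Levine's example \cite[\S2]{LevineST} shows that $n=0$ must be excluded. Question (2) has the following answer, proved in sections~\ref{sec:Double} and~\ref{sec:Example}.

\begin{IntroThm}\label{thm:Range}
Let $S$ be quasi-compact quasi-separated and let $n\ge1$. The forgetful functor $\SH^\fr_{S^1}(S)\to\SH_{S^1}(S)$ restricts to an equivalence between the full subcategories of objects $E$ with $f_nE=E$ and $f_{2n}E=0$. Thus $f_nE/f_{2n}E$ has unique framed transfers for every $S^1$-spectrum $E$. For $S=\Spec\C$ and every $n\ge1$, the equivalence fails if $2n$ is replaced by $2n+1$.
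\end{IntroThm}

For (3), let $S$ be noetherian of finite Krull dimension, and let $\DM^\eff(S)$ be Voevodsky's category of $\A^1$-local complexes of Nisnevich sheaves with transfers \cite{CD}. Consider the condition
\begin{itemize}
\item[(P)] For each $s\in S$ there is a local homomorphism $R\to\sO_{S,s}$, from a noetherian local ring with perfect residue field, which makes $\sO_{S,s}$ a filtered colimit of smooth $R$-algebras.
\end{itemize}
It holds if the residue fields of $S$ are perfect, so for $\Q$-schemes with arbitrary singularities and for rings of integers. It holds for smooth or strictly semistable schemes over rings of integers and, by Popescu's theorem, for all regular schemes over a field.

\begin{IntroThm}\label{thm:Cycles}
If $S$ satisfies \textup{(P)}, then $\DM^\eff_\fr(S)\simeq\DM^\eff(S)$, compatibly with the forgetful functors to $\SH_{S^1}(S)$. Hence, for $n\ge1$, the slice $s_nE$ of any $S^1$-spectrum over $S$ is the Eilenberg--MacLane spectrum of a unique homotopy invariant complex of Nisnevich sheaves with transfers.
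\end{IntroThm}

This is proved in section~\ref{sec:Final}. At points with imperfect residue field, its proof uses Druzhinin's strict homotopy invariance theorem, which we quote from the preprint \cite{Druzhinin}. Theorems~\ref{thm:Main} and~\ref{thm:Range} do not use that result. We do not settle (3) integrally when (P) fails; see remark~\ref{rem:Last}.

The closest earlier work on $S^1$-spectra is over fields. Bachmann--Yakerson \cite{BY} and Bachmann \cite{Bachmann} compared the hearts of the $n$-effective categories of $S^1$-spectra and of $T$-spectra. The Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} gives the range $2n$ over a field of characteristic zero for $n\ge2$, with a variant in characteristic $p$ after inverting $p$; in those cases one can deduce from it the equivalences of theorems~\ref{thm:Main} and~\ref{thm:Range}. These results compare $S^1$-spectra with $T$-spectra. Over a general base we have no cancellation theorem to return from $T$-spectra, and so we work in the effective categories. The $T$-stable counterpart of the comparison in theorem~\ref{thm:Cycles} was proved, with the residue characteristics inverted, in \cite{RO,HKO} over perfect fields and by Zhang \cite{Zhang} over noetherian schemes.

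Our method descends from Voevodsky's computation of the zero slice \cite{VZero}, which filters an Eilenberg--MacLane space by degree. Like Bachmann--Elmanto \cite{BE}, we replace symmetric powers by moduli of finite syntomic schemes. Over an imperfect field, codimension alone does not bound effectivity. The point is that the closed subsets appearing in the degree filtration are smooth pull-backs of subsets defined over $\Z$, and for these it does.

\ \\
{\bf Notation and conventions}.
Schemes are quasi-compact and quasi-separated, and categories are $\infty$-categories. $\Sm/S$ is the category of smooth separated $S$-schemes of finite presentation. For $W$ closed in $X\in\Sm/S$, we put $X^{(W)}:=X/(X\setminus W)$, as in \cite{LevineST}. A pointed presheaf and its suspension spectrum in $\SH_{S^1}(S)$ get the same name. We use the purity and localization theorems of \cite[\S3, theorems 2.23 and 2.21]{MV} freely. Weil restriction is written $\Res_{Z/U}$.

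\section{Slices over a base}

Let $\phi^*:\SH_{S^1}(S)\rightleftarrows\sD:\phi_*$ be an adjunction of presentable stable categories, with $\phi_*$ conservative and colimit-preserving. An object of $\sD$ is {\em $n$-effective} if it lies in the localizing subcategory generated by the $\phi^*(T^n\wedge X_+)$, $X\in\Sm/S$. We let $f_nM\to M$ be the universal map from an $n$-effective object, and $s_nM:=f_nM/f_{n+1}M$. Write $\sD_{[n,m)}$ for the category of $n$-effective $M$ with $f_mM=0$. The {\em $n$-slices} are the objects of $\sD_{[n,n+1)}$.

\begin{lem}\label{lem:Formal}
Suppose that $\phi_*$ preserves $r$-effective objects for all $r$.
\begin{enumerate}
\item $\phi_*$ commutes with each $f_r$. An object $M$ is $r$-effective, or satisfies $f_rM=0$, if and only if $\phi_*M$ has the same property.
\item Let $n<m$, and suppose that $E\to\phi_*\phi^*E$ has $m$-effective cofiber for all $n$-effective $E$. Then $\phi_*:\sD_{[n,m)}\to\SH_{S^1}(S)_{[n,m)}$ is an equivalence.
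\end{enumerate}
\end{lem}

\begin{proof}
By adjunction $\phi_*$ preserves the condition $f_rM=0$, so it preserves the triangle defining $f_r$. As $\phi_*$ is conservative, (1) follows. The functor in (2) has the left adjoint $E\mapsto\phi^*E/f_m\phi^*E$. The unit is an equivalence by (1) and the hypothesis, and the right adjoint is conservative.
\end{proof}

In $\SH_{S^1}$, the $c$-effective objects are preserved by pull-backs and by $p_\#$ for smooth $p$. They are also preserved by $i_*$ for a closed immersion $i$ with complement $j$. Indeed, $i_*$ preserves colimits, the $i^*X_+$ generate, and $i_*i^*E$ is the cofiber of $j_\#j^*E\to E$.

\begin{lem}\label{lem:Support}
Let $A$ be smooth over $\Z$, and let $W\subset A$ be closed, of codimension $\ge c$ in each fiber. Let $V\in\Sm/S$, let $V\to A_S$ be smooth, and let $W_V$ be the inverse image of $W$. Then $V^{(W_V)}$ is $c$-effective.
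\end{lem}

\begin{proof}
The prime fields are perfect. So there is a square-free $N$ such that, over $\Z[1/N]$ and over $\Z/N$, the set $W$ has a finite filtration by closed subsets whose differences are smooth. These pull back to smooth stratifications of $W_V$ over $S[1/N]$ and over $S\otimes\Z/N$. Over each of these two schemes, purity shows that $V^{(W_V)}$ is a finite extension of Thom spaces of bundles of rank $\ge c$, hence is $c$-effective. Now use the triangle $j_\#j^*\to\id\to i_*i^*$.
\end{proof}

The next lemma is an $S^1$-version of a case of \cite[proposition B.3]{BH}.

\begin{lem}\label{lem:Points}
If $E\in\SH_{S^1}(\Z)$ becomes $c$-effective over every prime field, then $E$ is $c$-effective.
\end{lem}

\begin{proof}
Replacing $E$ by $E/f_cE$, we may assume $\Omega_T^cE=0$, and must show $E=0$. Pull-back to $\Z_{(p)}$ or to $\Q$ commutes with $\Omega_T$. Thus $E_\Q=0$, and $E_{\Z_{(p)}}\simeq i_*E_{\F_p}$. Since $i_*$ is conservative and commutes with $\Omega_T$, we get $\Omega^c_TE_{\F_p}=0$, so $E_{\F_p}=0$. Hence $E$ vanishes over every $\Z_{(p)}$, and is zero.
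\end{proof}

We recall the theory of framed transfers, which goes back to Voevodsky and to Garkusha--Panin \cite{GP}, in the form given in \cite{EHKSY}. A framed correspondence from $U$ to $Y$ consists of a finite syntomic map $Z\to U$, a map $Z\to Y$, and a path from the cotangent complex $\LL_{Z/U}$ to $0$ in $K(Z)$. These form a space $h^\fr(Y)(U)$, which is a commutative monoid under disjoint union. A {\em framed presheaf} is a presheaf of spectra on the category of framed correspondences which takes finite sums to products. The $\A^1$-invariant Nisnevich-local ones form $\SH^\fr_{S^1}(S)$. In the adjunction
\[
\gamma^*:\SH_{S^1}(S)\rightleftarrows\SH^\fr_{S^1}(S):\gamma_*,
\]
the functor $\gamma^*$ is symmetric monoidal, and $\gamma^*Y_+=L_\mot B^\infty h^\fr(Y)$, where $B^\infty$ is the spectrum of a commutative monoid. We use the following facts.
\begin{itemize}
\item[(F1)] $\gamma_*$ is conservative, preserves colimits and commutes with $L_\mot$ \cite[propositions 3.2.14, 3.2.15]{EHKSY}. Both $\gamma_*$ and the algebra $\Z$ are compatible with arbitrary base change \cite[lemmas 16, 20]{Hoyois}.
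\item[(F2)] After inverting $T$, $\gamma^*$ is an equivalence, and $\Z$ corresponds to $\HZ\in\SH(S)$ \cite[theorems 18, 21]{Hoyois}.
\item[(F3)] Let $k$ be a perfect field. Then $\Sigma^\infty_T:\SH^\fr_{S^1}(k)\to\SH(k)$ is fully faithful. On connective framed presheaves, $L_\mot$ equals $L_\Nis L_{\A^1}$ and commutes with $\Omega_{\G_m}$ \cite[\S\S3.4, 3.5]{EHKSY}.
\item[(F4)] Over a perfect field, $\one\to\HZ$ has $1$-effective cofiber \cite{VZero,LevineHC}.
\end{itemize}

\section{Finite syntomic algebras}

For $d\ge1$, let $A_d$ be the $\Z$-scheme of syntomic commutative algebra structures on $\sO^d$. It is smooth, since the cotangent complex of a syntomic algebra has projective dimension $\le1$, so that deformations are unobstructed.

\begin{lem}\label{lem:Embdim}
In each geometric fiber of $A_d$, the algebras having a point of embedding dimension $\ge e$ form a closed subset of codimension $\ge e^2$.
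\end{lem}

\begin{proof}
Work over an algebraically closed field $\kappa$, and let $a\in A_d(\kappa)$. A local factor of the corresponding algebra has the form $\kappa[x_1,\ldots,x_m]_{(x)}/(\phi_1,\ldots,\phi_m)$. Consider the family
\[
\{(x,v,b):\phi(x)=v+bx\}\longrightarrow\{(v,b)\}=\A^m\times\A^{m\times m}.
\]
Its total space is the affine space with coordinates $(x,b)$. The map is quasi-finite at the origin, hence syntomic there. The embedding dimension of the fiber at $(x,b)$ is the corank of $D\phi(x)-b$, which is $\ge e$ in codimension $\ge e^2$.

Take the product of the bases over all local factors. Over an \'etale neighborhood $B$ of the origin, the components through $x=0$ form a finite free family of degree $d$. We obtain a map $B\to A_d\otimes\kappa$ through $a$, under which our subset pulls back to a subset of codimension $\ge e^2$. Since $B$ and $A_d\otimes\kappa$ are smooth, a component of codimension $c$ through $a$ has inverse image of codimension $\le c$. Thus $c\ge e^2$.
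\end{proof}

For $n\ge1$, let $A_{d,n}=A_d\times\A^{nd}$ be the scheme of pairs $(R,f)$, with $R\in A_d$ and $f\in R^n$. Define closed subsets
\[
W'\subset W\subset A_{d,n}
\]
as follows: on $W$ all $f_i$ are nilpotent, and on $W'$ the algebra $R/(f)$ has in addition dimension $\ge2$ as a vector space.

\begin{lem}\label{lem:Codim}
In each fiber over $\Z$, $W'$ has codimension $\ge2n$. If $d\ge2$, then $W$ has codimension $\ge n+1$.
\end{lem}

\begin{proof}
Let $R$ be a geometric point of $A_d$ with $r$ maximal ideals. The fiber of $W$ over $R$ has codimension $nr$ in $R^n$. So the part of $W$ with $r\ge2$ has codimension $\ge2n\ge n+1$.

Now let $R$ be local, with maximal ideal $\mathfrak m$ and embedding dimension $e$. If $e=0$, then $d=1$ and $W'$ is empty. If $e\ge1$, lemma~\ref{lem:Embdim} shows that the corresponding part of $W$ has codimension $\ge e^2+n$. A tuple $f\in\mathfrak m^n$ lies in $W'$ exactly when it fails to span $\mathfrak m/\mathfrak m^2$, which is a condition of codimension $\ge n-e+1$. Finally, $e^2+n+(n-e+1)\ge2n$.
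\end{proof}

\section{The degree filtration}

In this section $S$ is noetherian of finite Krull dimension, so that equivalences of Zariski or Nisnevich sheaves can be tested on stalks.

Let $\sF_d$ be the presheaf of groupoids on $\Sm/S$ of finite syntomic covers of degree $d$, and let $\sF^\fr_d\to\sF_d$ be the degree $d$ part of $h^\fr(S)$. For $U\in\Sm/S$, call a map $U\to\sF_d$ {\em versal} if it is induced by a smooth morphism $U\to(A_d)_S$.

We need a classical fact from Karoubi--Villamayor theory: for a commutative ring $R$, the map
\begin{equation}\label{eqn:KV}
|GL(R[\Delta^\bullet])|\to|\Omega K(R[\Delta^\bullet])|
\end{equation}
is an equivalence. Indeed, its delooping is a colimit of plus constructions, hence acyclic, and the source of the delooping has abelian fundamental group.

\begin{lem}\label{lem:Versal}
Let $\Psi$ be a colimit-preserving functor from presheaves over $\sF_d$ to $\SH_{S^1}(S)$, which inverts Zariski-local equivalences and the projections $\sU\times\A^1\to\sU$. If $\Psi(U)$ is $c$-effective for all versal $U$, then $\Psi(\sF_d^\fr)$ is $c$-effective.
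\end{lem}

\begin{proof}
The map $(A_d)_S\to\sF_d$ is Zariski-locally surjective, and its \v{C}ech nerve has the versal terms $(A_d)_S\times GL_d^r$. So it suffices to treat $\Psi(\sF_d^\fr\times_{\sF_d}U)$ for versal $U$. Let $Z\to U$ be the associated cover. The class of $\LL_{Z/U}$ in $K_0(Z)$ has rank zero, so it vanishes Zariski-locally on $U$. By Mayer--Vietoris we may assume that it vanishes. Then $\sF_d^\fr\times_{\sF_d}U$, as a presheaf over $U$, is $U'\mapsto\Omega K(Z\times_UU')$. By \eqref{eqn:KV}, $\Psi$ inverts the map from $\colim_r\Res_{Z/U}GL_r$ to this presheaf. Each $\Res_{Z/U}GL_r$ is smooth over $U$, hence versal.
\end{proof}

For any $\sP\to\sF_d$, the functor $\sU\mapsto(\sU\times_{\sF_d}\sP)_+$ preserves colimits and inverts the maps in the lemma. So do iterated cofibers of such functors, which are the only $\Psi$ we use.

Fix $n\ge1$ and an affine scheme $X\in\Sm/S$. Put
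\[
M:=h^\fr(\A^n\times X),\qquad N:=h^\fr((\A^n\setminus0)\times X),
\]
and let $Q=Q_n(X)$ be the cofiber of $N\to M$ in Nisnevich sheaves of commutative monoids. We point $Q$ by its zero. By (F1), $\gamma_*\gamma^*(T^n\wedge X_+)\simeq L_\mot B^\infty Q$, and the unit of adjunction factors as
\begin{equation}\label{eqn:Unit}
T^n\wedge X_+\xrightarrow{\alpha}Q\xrightarrow{\beta}\gamma_*\gamma^*(T^n\wedge X_+).
\end{equation}
Let $M_d\subset M$ be the part of degree $d$. Let $M_d^\circ\subset M_d$ consist of the correspondences for which no fiber of $Z\to U$ maps set-theoretically into $0\times X$. Let $Q_{\le d}\subset Q$ be the image sheaf of $\coprod_{e\le d}M_e$.

\begin{lem}\label{lem:Filtration}
We have $Q_{\le0}=*$, $Q=\colim_dQ_{\le d}$, and $Q_{\le d}/Q_{\le d-1}\simeq L_\Nis(M_d/M_d^\circ)$ for $d\ge1$.
\end{lem}

\begin{proof}
Let $U$ be a henselian local scheme of an object of $\Sm/S$. A finite $U$-scheme is a disjoint union of local schemes. Hence $M(U)\simeq M'(U)\times N(U)$ as monoids, where $M'(U)$ consists of the correspondences all of whose closed points map to $0\times X$. Thus $Q(U)\simeq M'(U)$, and $Q_{\le d}(U)$ is the part of degree $\le d$.

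The map $Z\to U$ is open, so the condition defining $M_d^\circ(U)$ can be tested on the closed fiber. Therefore
\[
M_d(U)=M_d^\circ(U)\amalg M'_d(U),\qquad Q_{\le d}(U)=Q_{\le d-1}(U)\amalg M'_d(U).
\]
So $M_d^\circ$ maps to $Q_{\le d-1}$, and $Q_{\le d}$ is the push-out of $M_d\leftarrow M_d^\circ\to Q_{\le d-1}$.
\end{proof}

\begin{prop}\label{prop:Q}
In \eqref{eqn:Unit}, the cofiber of $\alpha$ is $(n+1)$-effective, and the cofiber of $\beta$ is $2n$-effective.
\end{prop}

\begin{proof}
We have $M_1=\A^n\times X\times\Omega K$ and $M_1^\circ=(\A^n\setminus0)\times X\times\Omega K$. So the cofiber of $T^n\wedge X_+\to Q_{\le1}$ is $T^n\wedge X_+\wedge\Omega K$. By \eqref{eqn:KV}, the pointed space $\Omega K$ is motivically equivalent to $\colim_rGL_r$. The suspension of $GL_r$ is $(\A^{r^2})^{(\det=0)}$, which is $1$-effective by lemma~\ref{lem:Support}. Thus this cofiber is $(n+1)$-effective.

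Let $d\ge2$. Then $M_d/M_d^\circ=\Psi(\sF_d^\fr)$, where $\Psi$ sends a versal $U$, with cover $Z$, to
\[
V^{(W_V)},\qquad V:=\Res_{Z/U}(\A^n\times X\times_SZ).
\]
The scheme $V$ is smooth over $\Res_{Z/U}\A^n_Z$, which is smooth over $(A_{d,n})_S$. By lemmas~\ref{lem:Codim}, \ref{lem:Support} and~\ref{lem:Versal}, $M_d/M_d^\circ$ is $(n+1)$-effective. With lemma~\ref{lem:Filtration}, this proves the claim for $\alpha$. In particular, $Q$ is $n$-effective.

The bar construction $BQ$ has a skeletal filtration with layers $\Sigma^rQ^{\wedge r}$, $r\ge1$. Hence $\Sigma Q\to BQ$ has $2n$-effective cofiber, and $BQ$ is again $n$-effective. By induction, each $\Sigma B^mQ\to B^{m+1}Q$ has $2n$-effective cofiber. As $B^\infty Q=\colim_m\Sigma^{-m}B^mQ$, the claim for $\beta$ follows.
\end{proof}

\section{The higher slices}\label{sec:Slices}

Now let $S$ be arbitrary.

\begin{thm}\label{thm:Unit}
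Let $n\ge1$, and let $E\in\SH_{S^1}(S)$ be $n$-effective. Then the cofiber $C(E)$ of $E\to\gamma_*\gamma^*E$ is $(n+1)$-effective. Consequently, $\gamma_*$ preserves and detects $r$-effectivity for every $r$.
\end{thm}

\begin{proof}
The functor $C$ preserves colimits, so we may take $E=T^n\wedge X_+$. It commutes with base change by (F1), so by noetherian approximation we may assume $S$ of finite type over $\Z$. By Mayer--Vietoris we may assume $X$ affine. Since $2n\ge n+1$, proposition~\ref{prop:Q} gives the first assertion. It follows that $\gamma_*$ takes the generators $\gamma^*(T^r\wedge X_+)$ to $r$-effective objects, and lemma~\ref{lem:Formal}(1) applies.
\end{proof}

\begin{lem}\label{lem:Z}
The cofiber $J$ of $\one\to\Z$ in $\SH^\fr_{S^1}(S)$ is $1$-effective.
\end{lem}

\begin{proof}
Over a prime field this follows from (F2), (F3) and (F4). By (F1), theorem~\ref{thm:Unit} and lemma~\ref{lem:Points}, $\gamma_*J$ is $1$-effective over $\Z$, and hence so is $J$. The general case follows by base change.
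\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Main}]
The left adjoint of $\EM$ is $E\mapsto\Z\otimes\gamma^*E$, and the unit is the composition
\[
E\to\gamma_*\gamma^*E\to\gamma_*(\Z\otimes\gamma^*E).
\]
The two cofibers are $C(E)$ and $\gamma_*(J\otimes\gamma^*E)$. If $E$ is $n$-effective with $n\ge1$, both are $(n+1)$-effective, by theorem~\ref{thm:Unit} and lemma~\ref{lem:Z}. Hence $\EM$ preserves $r$-effectivity for all $r$, and lemma~\ref{lem:Formal} gives the commutation with the slice towers and the equivalence. We may take
\[
M_n(E):=s_n(\Z\otimes\gamma^*f_nE).
\]
By lemma~\ref{lem:Formal}(1), any motive $M$ with $\EM(M)\simeq s_nE$ is an $n$-slice, which gives the uniqueness.
\end{proof}

\begin{rem}
As $\EM$ commutes with $\Omega_T$, all the spectra $\Omega_T^ms_nE$, $n\ge1$, are motives too. In characteristic zero, \cite[\S8]{LevineST} constructs transfers up to homotopy on $\Omega^n_Ts_nE\simeq s_0\Omega^n_TE$.
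\end{rem}

\section{Double points}\label{sec:Double}

To pass from $n+1$ to $2n$ we use the principle behind the geometric proofs of Freudenthal's theorem: double points occur in twice the codimension.

\begin{prop}\label{prop:Assembly}
For $n\ge1$, $m\ge0$ and $X\in\Sm/S$, the natural map
\[
T^m\wedge X_+\wedge\gamma_*\gamma^*T^n\to\gamma_*\gamma^*(T^{m+n}\wedge X_+)
\]
has $(2n+m)$-effective cofiber.
\end{prop}

\begin{proof}
As before, we may assume that $S$ is of finite type over $\Z$, and that $X$ is affine and \'etale over some $\A^l_S$. Put $Y=\A^m\times X$. Our map is induced by $Y\times h^\fr(\A^n)\to h^\fr(Y\times\A^n)$, which adds to a correspondence a constant map $Z\to Y$. By proposition~\ref{prop:Q}, we may replace it by
\[
T^m\wedge X_+\wedge Q_n(S)\to Q_{m+n}(X).
\]
(The construction of $Q$ and its properties apply equally to $X=S$.) This map respects the degree filtrations. Its cofiber on the $d$th layers is $\Psi(\sF_d^\fr)$, for a functor $\Psi$ as in lemma~\ref{lem:Versal} which we now describe on a versal $U$ with cover $Z$.

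Let $p:V=\Res_{Z/U}\A^n_Z\to S$, with universal map $f:Z_V\to\A^n$. Let $P\to V$ be the smooth scheme of maps from $Z_V$ to $Y$, and let $P_0\subset P$ be the closed subset where the $m$ coordinates of the map to $\A^m$ are nilpotent. The constant maps give a morphism
\[
(Y\times_SV)^{(0\times X\times_SV)}\to P^{(P_0)}
\]
in $\SH_{S^1}(V)$; let $D$ be its cofiber. By localization,
\[
\Psi(U)=p_\#i_*i^*D,\qquad i:W_V\to V.
\]

Give $W\setminus W'\subset A_{d,n}$ the reduced structure, and $W_V\setminus W'_V$ the structure pulled back from it. Over $W\setminus W'$, the finite scheme $f^{-1}(0)$ has fibers of degree one. It is therefore a closed subscheme of the base with full support, hence equal to the base. So over $W_V\setminus W'_V$ the cover has a section, whose ideal $I=(f)$ is nilpotent and is a locally free module over the base. Since $Y$ is \'etale over $\A^{m+l}_S$, evaluation on this section makes $P$, over $W_V\setminus W'_V$, the vector bundle with fiber $I^{m+l}$ over the corresponding base change of $Y$. The constant maps form the zero section, and $P_0$ is the inverse image of $0\times X$. Thus $D$ vanishes on $W_V\setminus W'_V$.

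By localization, we may now replace $W_V$ by $W'_V$ in the formula for $\Psi(U)$. That is, $\Psi(U)$ is the cofiber of a map
\[
T^m\wedge X_+\wedge V^{(W'_V)}\to P^{(P_0\times_VW'_V)}.
\]
The scheme $P$ is smooth over $(A_{d,n+m})_S$. By lemma~\ref{lem:Codim}, the support on the right is the inverse image of a closed subset of $A_{d,n+m}$ of fiberwise codimension $\ge2n+m$. So both terms are $(2n+m)$-effective by lemma~\ref{lem:Support}, and lemma~\ref{lem:Versal} finishes the proof.
\end{proof}

\begin{proof}[Proof of the equivalence in theorem~\ref{thm:Range}]
By lemma~\ref{lem:Formal}, we have to show that $C(T^n\wedge X_+)$ is $2n$-effective. Proposition~\ref{prop:Assembly} with $m=0$ reduces us to $C_n:=C(T^n)$. By (F1) and lemma~\ref{lem:Points}, we may then assume that $S$ is the spectrum of a prime field.

The $C_r$ form a $T$-prespectrum. It represents the cofiber of $\one\to\gamma_*\gamma^*\one$ in $\SH(S)$, which is zero by (F2). Thus
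\[
\colim_{r\ge n}\Sigma_T^{n-r}\Sigma_T^\infty C_r=0.
\]
By proposition~\ref{prop:Assembly} with $m=1$, the map $T\wedge C_r\to C_{r+1}$ has $(2r+1)$-effective cofiber. So the $r$th transition map in the colimit has $(n+r)$-effective cofiber, and $\Sigma^\infty_TC_n$ is $2n$-effective. By (F3), so is $\gamma^*C_n$, and by theorem~\ref{thm:Unit}, so is $\gamma_*\gamma^*C_n$.

We know that $C_n$ is $1$-effective. If it is $r$-effective with $1\le r<2n$, the triangle $C_n\to\gamma_*\gamma^*C_n\to C(C_n)$ and theorem~\ref{thm:Unit} show that it is $(r+1)$-effective. Hence it is $2n$-effective.
\end{proof}

\section{An example}\label{sec:Example}

We prove the last assertion of theorem~\ref{thm:Range}, using the simplicial Steenrod operations on motivic cohomology (compare \cite{GW}). Let $S=\Spec\C$. The objects $\Z/2(n)$ and $\Z/2(2n)[i]$ are slices, and lie in $\SH^\fr_{S^1}(\C)_{[n,2n+1)}$.

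By (F3), the maps $\Z/2(n)\to\Z/2(2n)[i]$ in this category are the endomorphisms of $\HZ/2$ of bidegree $(i,n)$. The bigraded endomorphisms of $\HZ/2$ form a free $\F_2[\tau]$-module on the admissible monomials, with $\tau$ of bidegree $(0,1)$; see \cite[theorem 1.1]{HKO}. Only finitely many admissible monomials have weight $\le n$. So there are no nonzero maps for $i\gg0$.

Let $E$ and $F$ be the presheaves of spectra underlying $\Z/2(n)$ and $\Z/2(2n)$. Motivic cohomology mod $2$ is a presheaf of graded $E_\infty$-algebras over $\F_2$. The Tate diagonal and the product therefore give, for each $i\ge1$, a map in $\SH_{S^1}(\C)$
\[
E\to(E\wedge E)^{tC_2}\to F^{tC_2}\to F_{hC_2}[1]=\bigoplus_{j\ge1}F[j]\to F[i].
\]
On $\Spec\C$ the graded algebra is the discrete ring $\F_2[\tau]$, and this map evaluates to the topological operation $Sq^i:H\F_2\to H\F_2[i]$ \cite[theorem IV.1.15]{NS}. It is thus nonzero for all $i\ge1$, and $\gamma_*$ is not full on the range $[n,2n+1)$.

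\section{The spectrum of relative cycles}

From now on $S$ is noetherian of finite Krull dimension. Let $c(U,Y)=\Z_\tr(Y)(U)$ be the group of finite correspondences, defined by the relative cycles of \cite{SV}. We refer to \cite[\S\S8--11]{CD} for $\DM^\eff(S)$ and its stabilization $\DM(S)$. The forgetful functor $\DM^\eff(S)\to\SH_{S^1}(S)$ is conservative, preserves colimits and commutes with motivic localization.

Taking cycles is a symmetric monoidal functor from framed to finite correspondences \cite[\S5.3]{EHKSY}, and $\Z_\tr(S)$ restricts to the algebra $\Z$. This gives an adjunction
\[
\epsilon^*:\DM^\eff_\fr(S)\rightleftarrows\DM^\eff(S):\epsilon_*.
\]
For $E\in\SH_{S^1}(S)$, we write the underlying map of its unit at $\Z\otimes\gamma^*E$ as
\begin{equation}\label{eqn:Compare}
\sZ_\fr(E)\to\sZ(E).
\end{equation}
Thus $\sZ(X_+)=L_\mot\Z_\tr(X)$, and \eqref{eqn:Compare} is an equivalence for $E=S_+$.

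Let $u^*:\SH(S)\rightleftarrows\DM(S):u_*$ be the stable adjunction, and let $H_S:=u_*\one$ be Voevodsky's Eilenberg--MacLane spectrum. The forgetful functors commute with $\Omega_T$ and filtered colimits, hence with spectrification. So the prespectra $(\sZ(T^r\wedge E))_r$ and $(\sZ_\fr(T^r\wedge E))_r$ represent $u_*u^*\Sigma^\infty_TE$ and $\HZ\wedge E$, respectively.

The groups $c(-,Y)$ commute with filtered colimits of noetherian rings $R_\alpha$ whose colimit $R$ is noetherian. For dominant transition maps this is in \cite[\S\S8.3, 9.3]{CD}. The general case follows because the system $(R_\alpha)$ is ind-isomorphic to the system of its images in $R$. Consequently $\sZ$ and $H_S$ commute with smooth base change, and with base change to a noetherian filtered colimit of smooth algebras.

\begin{lem}\label{lem:Effective}
If $S$ satisfies \textup{(P)}, then $s^*H_S\in\SH(k(s))$ is effective for all $s\in S$.
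\end{lem}

\begin{proof}
By the preceding remark we may assume that $k=k(s)$ is perfect. It suffices to show that $s^*\sZ(T^n)$ is $n$-effective for all $n$.

Let $\sP$ be the category of pairs $(U,W)$, with $U\in\Sm/S$ and $W\subset\A^n_U$ a closed subset finite over $U$. A morphism $(U',W')\to(U,W)$ is a map $g:U'\to U$ with $g^{-1}W\subset W'$. The group $z(U,W)\subset c(U,\A^n)$ of cycles supported in $W$ is contravariant on $\sP$, and $\Theta(U,W):=(\A^n_U)^{(W)}$ is covariant. We compute the derived coend $z\otimes_\sP\Theta$ in presheaves of spectra.

Fix $V\in\Sm/S$ and $a\in\A^n(V)$. The functor $(U,W)\mapsto\Hom_S(V,U)$ is the filtered colimit of the functors corepresented by the pairs $(V,W')$. Its coend with $z$ is therefore $c(V,\A^n)$. The subfunctor of those $g$ for which $g^{-1}W$ misses $a$ is the same colimit over the $W'$ missing $a$, and its coend with $z$ is the group of cycles missing $a$. Translating by $-a$ and summing over $a$, we find, naturally in $V$,
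\[
(z\otimes_\sP\Theta)(V)\simeq\Z[\A^n(V)]\otimes\bigl(c(V,\A^n)/c(V,\A^n\setminus0)\bigr).
\]
After motivic localization this is $\A^n_+\wedge\sZ(T^n)\simeq\sZ(T^n)$. Thus $\sZ(T^n)$ lies in the localizing subcategory generated by the $\Theta(U,W)$.

Finally, $W_k$ has codimension $\ge n$ in $\A^n_{U_k}$, and has a smooth stratification since $k$ is perfect. By purity, $s^*\Theta(U,W)$ is $n$-effective.
\end{proof}

The next argument follows the pattern of \cite[lemma 17, theorem 18]{Hoyois}, with open subschemes of projective space as the generators.

\begin{lem}\label{lem:Projection}
The natural map $\theta_S(E):H_S\wedge E\to u_*u^*E$ is an equivalence for all $E\in\SH(S)$.
\end{lem}

\begin{proof}
Over any base, the $E$ for which $\theta(E)$ is an equivalence form a localizing subcategory, stable under smashing with invertible objects. The category $\SH(S)$ is generated by the twists of those $X_+$ for which $X$ is closed, with trivial normal bundle, in an open subscheme $V$ of some $P=\P^N_S$. For these, $V^{(X)}\simeq T^c\wedge X_+$. So it suffices to treat $E=V_+$, for $V\subset P$ open.

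First, $\theta_P(V_+)$ is an equivalence. Indeed, for $Y\in\Sm/P$, consider the map of presheaves on $\Sm/P$
\[
\Z_\tr(Y)\wedge V_+\to\Z_\tr(Y\times_PV).
\]
On a henselian local $U$ lying over $V$, it is the identity. On any other henselian local $U$ both sides vanish, because a non-empty finite $U$-scheme meets the closed fiber.

Let $\pi:P\to S$ be the projection and $\Sigma_\pi$ the suspension by its tangent bundle. In $\DM$, as in $\SH$, localization holds for closed immersions of smooth $S$-schemes, and the purity transformation $\pi_\#\to\pi_*\Sigma_\pi$ is an equivalence \cite[\S\S11.3, 11.4]{CD}. This transformation is built from exchange maps and the push-forward along the diagonal of $\pi$, so it is compatible with $u^*$. Hence $u^*\pi_*\to\pi_*u^*$ is an equivalence.

Put $F=\Sigma_\pi V_+\in\SH(P)$, so that $\pi_*F\simeq V_+$. By adjunction, the composition of $\theta_S(\pi_*F)$ with $u_*u^*\pi_*F\simeq\pi_*u_*u^*F$ is
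\[
H_S\wedge\pi_*F\to\pi_*(H_P\wedge F)\xrightarrow{\pi_*\theta_P(F)}\pi_*u_*u^*F.
\]
The first map is an equivalence by the projection formula for $\pi$, since $H_P\simeq\pi^*H_S$. The second is one because $\theta_P(V_+)$ is.
\end{proof}

\section{Cancellation along a fiber}

To return from $T$-spectra to $S^1$-spectra, we prove a cancellation theorem after pull-back to a point $s\in S$. Put $k=k(s)$. If $k$ is imperfect we need (F3) for $k$, and here we rely on \cite{Druzhinin}. Its main theorem states that, over any field, the Nisnevich sheaf associated to an $\A^1$-invariant quasi-stable framed linear presheaf has $\A^1$-invariant cohomology. As explained in its \S1.1, this removes the hypothesis on the field from the results of \cite{GP,EHKSY}, and so from (F3).

We may replace $S$ by $\Spec\sO_{S,s}$. For affine $V\in\Sm/S$, let $V^h$ be the henselization along the closed fiber $V_k$; presheaves are evaluated on $V^h$ by taking the colimit over affine \'etale neighborhoods. The use of $V^h$ to compute $s^*$ is taken from \cite{DKO}. Let $G=\A^1\setminus0$.

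\begin{lem}\label{lem:Hensel}
Let $F$ be a framed presheaf over $S$. Let $V\in\Sm/S$ be affine, with $V_k$ irreducible with generic point $\eta$. For $a\ge0$, restriction to the closed fiber is an equivalence
\[
\colim_{V'}\bigl|F\bigl((V'\times G^a\times\Delta^\bullet)^h\bigr)\bigr|\to(s^*L_\mot F)(\eta\times G^a),
\]
where $V'$ runs over the affine open neighborhoods of $\eta$ in $V$.
\end{lem}

\begin{proof}
Both sides preserve colimits in $F$, and invert maps which are equivalences on affine schemes. So we may take $F=B^\infty h^\fr(X)$ with $X$ affine. By (F1) and (F3), the target is then $B^\infty|h^\fr(X_k)(\eta\times G^a\times\Delta^\bullet)|$. It is therefore enough to show that, for affine $U\in\Sm/S$, the map
\begin{equation}\label{eqn:Lift}
|P((U\times\Delta^\bullet)^h)|\to|P(U_k\times\Delta^\bullet)|
\end{equation}
is an equivalence for $P=h^\fr(X)$.

The presheaf of normally framed correspondences to $X$ is a filtered colimit of smooth quasi-projective $S$-schemes, and its map to $h^\fr(X)$ is an $L_{\A^1}$-equivalence on affine schemes \cite[theorem 5.1.5 and \S2.3]{EHKSY}. Both sides of \eqref{eqn:Lift} preserve colimits and $\A^1$-homotopies in $P$, so they do not distinguish $P$ from $L_{\A^1}P$. Hence we may assume that $P$ is a smooth quasi-projective scheme.

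In that case the underlying map of simplicial sets is a trivial Kan fibration. A lifting problem in dimension $m$ amounts to a map to $P$ from the closed subscheme
\[
\Gamma=(U\times\partial\Delta^m)^h\cup(U_k\times\Delta^m)\subset(U\times\Delta^m)^h,
\]
and this is a henselian pair. As $\Gamma$ is affine, the map lifts to an affine vector bundle torsor over $P$ (Jouanolou's device). It then extends by Hensel's lemma for smooth affine schemes \cite{Elkik}.
\end{proof}

\begin{prop}\label{prop:Cancel}
For $E\in\SH_{S^1}(S)$, the map $s^*\sZ(E)\to\Omega_{\G_m}s^*\sZ(E\wedge\G_m)$ is an equivalence.
\end{prop}

\begin{proof}
We adapt Voevodsky's argument \cite{VCancel} to henselizations. Let $e:G\to G$ be the constant map with value $1$, and let $\iota=\id-e$.

Let $V,Y\in\Sm/S$ be affine, and let $Z\in c((V\times G)^h,Y\times G)$. Write $t$ and $y$ for the coordinates on the source and target copies of $G$, and let $g$ be $t^m-1$ or $t^m-y$. Represent $Z$ over an affine \'etale neighborhood of $V_k\times G$. After base change to $V^h$, it is a relative cycle of dimension one over $V^h$. Let $D$ be the zero locus of $g$ on its support.

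For $m\gg0$, the closed fiber $D_k$ is finite over $V_k$. This is clear for $t^m-1$. For $t^m-y$, note that on the closed fiber of the support, $y$ and $y^{-1}$ satisfy monic equations over $\sO(V_k)[t^{\pm1}]$. Substituting $y=t^m$ with $m\gg0$ gives monic equations for $t$ and $t^{-1}$ over $\sO(V_k)$.

Since $(V^h,V_k)$ is henselian, Zariski's main theorem gives a decomposition $D=D^f\amalg D'$, with $D^f$ finite over $V^h$ and $D'_k=\emptyset$. It is unique, hence compatible with maps $V_1^h\to V^h$. Away from $D'$, the divisor of $g$ meets $Z$ properly in every fiber. By \cite[\S3]{VCancel}, the intersection is a relative cycle of dimension zero, and its formation commutes with base change. It is supported on $D^f$, so it pushes forward to an element $\rho_g(Z)\in c(V^h,Y)$. Put
\[
\rho_m:=\rho_{t^m-1}-\rho_{t^m-y}.
\]
On any finite set of cycles, and for $m\gg0$, this operation is additive. It commutes with pull-back in $V$, with push-forward in $Y$, and with the product by $\iota$ in a further variable. Moreover $\rho_m(z\times\id)=mz-(m-1)z=z$ and $\rho_m(z\times e)=0$, so
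\begin{equation}\label{eqn:Rho}
\rho_m(z\times\iota)=z.
\end{equation}

We turn to the proposition. We may take $E=X_+$ with $X$ affine. Equivalences in $\SH_{S^1}(k)$ are detected at generic points of smooth $k$-schemes \cite{Morel}, and each such point $\eta$ arises as in lemma~\ref{lem:Hensel}. Let $N_a$ be the summand of the complex
\[
\colim_{V'}c\bigl((V'\times G^a\times\Delta^\bullet)^h,X\times G^a\bigr)
\]
cut out by $\iota$ in all $2a$ copies of $G$. By lemma~\ref{lem:Hensel},
\[
N_a\simeq\bigl(\Omega^a_{\G_m}s^*\sZ(X_+\wedge\G_m^{\wedge a})\bigr)(\eta),
\]
and we must show that $-\times\iota:N_0\to N_1$ is a quasi-isomorphism.

Each map $-\times\iota:N_a\to N_{a+1}$ is injective on homology: if $z\times\iota=\partial w$, then $z=\partial\rho_m(w)$ for $m\gg0$, by \eqref{eqn:Rho}. Now let $z\in N_1$ with $\partial z=0$. The cyclic permutation of $\G_m^{\wedge3}$ is homotopic to the identity in $\SH_{S^1}$. Applying it in both source and target, we see that $z\times\iota\times\iota$ is homologous to $\iota\times z\times\iota$. By injectivity, $z\times\iota-\iota\times z=\partial w$ in $N_2$. Applying $\rho_m$ in the last variable, with $m\gg0$, gives
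\[
z-\iota\times\rho_m(z)=\partial\rho_m(w).
\]
So the class of $z$ comes from $N_0$.
\end{proof}

\section{Transfers for finite correspondences}\label{sec:Final}

\begin{proof}[Proof of theorem~\ref{thm:Cycles}]
The functor $\epsilon_*$ is conservative and preserves colimits. So it suffices to show that \eqref{eqn:Compare} is an equivalence for all $E$. By (F1) and \cite[corollary 14]{Hoyois}, this may be checked after pull-back to each point $s\in S$. Consider the map of prespectra over $k(s)$
\begin{equation}\label{eqn:Prespectra}
\bigl(s^*\sZ_\fr(T^r\wedge E)\bigr)_r\to\bigl(s^*\sZ(T^r\wedge E)\bigr)_r.
\end{equation}
The source is an $\Omega$-spectrum by (F1) and (F3), and the target is one by proposition~\ref{prop:Cancel}. By lemma~\ref{lem:Projection}, the induced map in $\SH(k(s))$ is
\[
(s^*\HZ\to s^*H_S)\wedge s^*E.
\]
For $E=S_+$, the map \eqref{eqn:Prespectra} is an equivalence in level $r=0$. Hence $s^*\HZ\to s^*H_S$ induces an equivalence of effective covers. The source is effective by (F2), and the target by lemma~\ref{lem:Effective}, so this map is an equivalence. Thus \eqref{eqn:Prespectra} is a stable equivalence of $\Omega$-spectra for every $E$, and is an equivalence in level $0$. The assertion on slices now follows from theorem~\ref{thm:Main}.
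\end{proof}

\begin{rem}\label{rem:Last}
Condition (P) was used only to know that each $s^*H_S$ is effective. Conversely, if $\epsilon^*$ is an equivalence, then $H_S\simeq\HZ$ is effective. So $\DM^\eff_\fr(S)\to\DM^\eff(S)$ is an equivalence exactly when $H_S$ is effective, which is part of what Voevodsky's zero slice conjecture \cite{VOpen} asserts for $S$. We do not determine for which $S$ outside (P) this holds. Nor do we decide whether, over such $S$, the positive slices might carry an action of finite correspondences without that equivalence. Their structure as objects of $\DM^\eff_\fr(S)$ exists and is unique in all cases, by theorem~\ref{thm:Main}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABH} A. Asok, T. Bachmann, M. J. Hopkins, {\em On $\P^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem{Bachmann} T. Bachmann, {\em The zeroth $\P^1$-stable homotopy sheaf of a motivic space}, arXiv:2003.12021.

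\bibitem{BE} T. Bachmann, E. Elmanto, {\em Voevodsky's slice conjectures via Hilbert schemes}, arXiv:1912.01595.

\bibitem{BH} T. Bachmann, M. Hoyois, {\em Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).

\bibitem{BY} T. Bachmann, M. Yakerson, {\em Towards conservativity of $\G_m$-stabilization}, Geom. Topol. 24 (2020).

\bibitem{CD} D.-C. Cisinski, F. D\'eglise, {\em Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{Druzhinin} A. Druzhinin, {\em Strict homotopy invariance via compactified homotopies and correspondences, and fibres of essentially smooth schemes over one-dimensional base schemes}, arXiv:2108.01006.

\bibitem{DKO} A. Druzhinin, H. Kolderup, P. A. {\O}stv{\ae}r, {\em Strict $\A^1$-invariance over the integers}, arXiv:2012.07365.

\bibitem{Elkik} R. Elkik, {\em Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

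\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, {\em Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

\bibitem{GP} G. Garkusha, I. Panin, {\em Framed motives of algebraic varieties (after V. Voevodsky)}, J. Amer. Math. Soc. 34 (2021).

\bibitem{GW} B. Guillou, C. Weibel, {\em Unstable operations in \'etale and motivic cohomology}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Hoyois} M. Hoyois, {\em The localization theorem for framed motivic spaces}, Compos. Math. 157 (2021).

\bibitem{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r, {\em The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

\bibitem{LevineHC} M. Levine, {\em The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem{LevineST} M. Levine, {\em Slices and transfers}, Doc. Math., Extra Vol. Suslin (2010), 393--443.

\bibitem{Morel} F. Morel, {\em The stable $\A^1$-connectivity theorems}, $K$-Theory 35 (2005).

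\bibitem{MV} F. Morel, V. Voevodsky, {\em $\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem{NS} T. Nikolaus, P. Scholze, {\em On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{Pelaez} P. Pelaez, {\em Multiplicative properties of the slice filtration}, Ast\'erisque 335 (2011).

\bibitem{RO} O. R\"ondigs, P. A. {\O}stv{\ae}r, {\em Modules over motivic cohomology}, Adv. Math. 219 (2008).

\bibitem{SV} A. Suslin, V. Voevodsky, {\em Relative cycles and Chow sheaves}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

\bibitem{VOpen} V. Voevodsky, {\em Open problems in the motivic stable homotopy theory, I}, in: Motives, polylogarithms and Hodge theory, Part I, International Press, 2002.

\bibitem{VZero} V. Voevodsky, {\em On the zero slice of the sphere spectrum}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem{VCancel} V. Voevodsky, {\em Cancellation theorem}, Doc. Math., Extra Vol. Suslin (2010); arXiv:math/0202012.

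\bibitem{Zhang} B. Zhang, {\em Voevodsky's motives and zeroth slice of motivic sphere}, arXiv:2610.34898.

\end{thebibliography}

\end{document}
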